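\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lessapprox}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fq}{\mathfrak q}

\begin{document}
\title{A kinetic gauge for NLS on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure local well-posedness of the radial cubic Schr\"odinger equation on the three-dimensional ball for the Gaussian data $\sum n^{-\alpha}g_n\mathbf e_n$ with $\alpha\ge41/50$. Burq, Camps, Sun and Tzvetkov had obtained $\alpha>17/18$. Our range crosses $\alpha=5/6$, below which four-wave collisions add an unbounded term $c_\alpha t|t|n^{5-6\alpha}$ to the phase of the $n$-th mode. The proof combines a gauge built from the collision integral, two arithmetic counting estimates, and Gaussian bounds for Picard iterates of arbitrary order.
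\end{abstract}
\maketitle

\section{Introduction}
We study radial solutions of
\begin{equation}\tag{NLS}\label{NLS}
(i\partial_t+\Delta)u=|u|^2u,\qquad u|_{\partial\mathbf B}=0,
\end{equation}
on the ball $\mathbf B\subset\R^3$ of radius $\pi$. Anton \cite{An} proved local well-posedness in $H^s_{\rm rad}$ above the scaling exponent $s=1/2$. After Tzvetkov's work on the disc \cite{Tz}, Bourgain and Bulut \cite{BB} constructed the Gibbs dynamics, which lives just below $H^{1/2}$. This regularity is also critical for the probabilistic scaling of Deng, Nahmod and Yue \cite{DNY}. Burq, Camps, Sun and Tzvetkov \cite{BCST} went below it by correcting the linear frequencies. Here we go further, into a regime where the correction has to depend on time.

\subsection{Statement of the main result}
Let $\mathbf e_n=\sin(n|x|)/(\sqrt2\pi|x|)$, let $g_n$ be independent standard complex Gaussians, and set
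\[
\phi_\alpha=\sum_{n\ge1}n^{-\alpha}g_n\mathbf e_n,\qquad\alpha\le1 .
\]
The Gibbs measure corresponds to $\alpha=1$. Let $u_N\in C(\R;H^2\cap H^1_0)$ be the solution of \eqref{NLS} whose datum is the part $n\le N$ of this series. The main theorem of \cite{BCST} states that $u_N$ converges almost surely, locally in time, when $\alpha>17/18$.

\begin{theorem}\label{main}
Let $41/50\le\alpha\le1$. Almost surely there is $T>0$ such that $(u_N)_{N\ge1}$ converges in $C([-T,T];H^s_{\rm rad})$ for every $s<\alpha-\frac12$, and in $L^3([-T,T]\times\mathbf B)$. The limit $u$ solves \eqref{NLS} in the sense of distributions, with datum $\phi_\alpha$.
\end{theorem}

\subsection{Overview of the main ingredients}
\subsubsection{The gauge transform}
For $\vec n=(n_1,n_2,n_3,n_4)$ put
\[
\gamma_{\vec n}=\int_{\mathbf B}\mathbf e_{n_1}\mathbf e_{n_2}\mathbf e_{n_3}\mathbf e_{n_4},\qquad[f]=f(n_1)-f(n_2)+f(n_3)-f(n_4),\qquad\Omega=[n^2].
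\]
The resonant part of the nonlinearity shifts the frequency of the $n$-th mode by $2\sum_m\gamma_{nnmm}|u_m(t)|^2$, which has size $n^{2-2\alpha}$. In \cite{BCST} the initial mean of this shift is moved into the linear flow, and its variation is written as a quartic flux, as in \cite{TT,OTW}. We keep both ideas.

The flux, however, has nonzero mean. Collisions change the mass near frequency $n$ by a proportion $|t|n^{3-4\alpha}$, and hence change the shift by $|t|n^{5-6\alpha}$. This cannot be treated as a perturbation when $\alpha<5/6$, so we put it into the gauge as well.

For $N\in\mathbb N\cup\{\infty\}$ let $\rho(y)=y^{-2\alpha}\mathbf 1_{1\le y\le N}$, $\rho_i=\rho(y_i)$ and
\[
\cC=\rho_2\rho_3\rho_4-\rho_1\rho_3\rho_4+\rho_1\rho_2\rho_4-\rho_1\rho_2\rho_3 .
\]
Let $d\Sigma=\delta([y^2])\,dy$ be the natural measure on the resonant cone $\{[y^2]=0\}$, and let $c_0=1/(4\pi^2)$. Define
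\begin{equation}\label{munu}
\begin{aligned}
\mu(x)&=2c_0\int\min(x,y)\rho(y)\,dy,\\
\nu(x)&=\pi c_0^3\int_{[1,\infty)^4}(\min_iy_i)^2\,\cC\,[\min(x,\cdot)]\,d\Sigma .
\end{aligned}
\end{equation}
The second expression is a wave kinetic collision integral in weak form; compare \cite{EV,DH}.

\begin{theorem}[Quantitative statement]\label{quan}
In Theorem \ref{main} one can arrange that $\PP(T<\tau)\le C\exp(-\tau^{-c})$. With $N=\infty$ in \eqref{munu},
\[
u(t)=\sum_ne^{-i(tn^2+t\mu(n)+t|t|\nu(n)+\Theta_n(t))}\frac{g_n}{n^\alpha}\mathbf e_n+w(t),\qquad w\in C([-T,T];H^{\alpha-3/8}),
\]
where the $\Theta_n$ are real and continuous, and $\sum_n\|\Theta_{n+1}-\Theta_n\|_{L^\infty}<\infty$. If $\alpha<5/6$, then $n^{6\alpha-5}\nu(n)$ tends to a constant $c_\alpha\in(0,\infty)$.
\end{theorem}

\subsubsection{Counting}
For the corrected frequencies the divisor bound loses a factor $n^{2-2\alpha}$, which is too much when $\alpha\le5/6$. With one frequency fixed, we halve this exponent by Linnik's bound for close pairs on a ternary quadric; see \cite{BR} for a related argument on spheres. With four free frequencies we need an asymptotic formula, to show that the mean flux hardly reacts to bounded changes of the phases. We obtain it from the Kuznetsov formula, as in the additive divisor problem \cite{DI2}.

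\subsubsection{Iterates of high order}
For $\alpha\le5/6$ even the nonresonant cubic iterate is too rough for the deterministic theory, and we expand to high order. We use the tensor norms of \cite{DNY} and, as in \cite{Ka}, the noncommutative Khintchine inequality. To avoid most diagrams, we propagate a bound on the derivative with respect to the data, in the spirit of \cite{LOTT}. The remaining expectations are controlled by an approximate invariance under time translation.

\subsection{Further remarks}
The threshold conjectured in \cite{BCST} is $3/4$, and we do not reach it. The obstruction in our proof is arithmetic. Two successive gains from the ternary count must beat the size $n^{5-6\alpha}$ of the kinetic term. At $\alpha=41/50$ this is the inequality $2\cdot0.042>0.08$. The range $3/4<\alpha<41/50$ remains open.

\subsection{Organization of the article}
Section \ref{s2} derives both theorems from Proposition \ref{key}. Sections \ref{s3}--\ref{s5} contain the counting, deterministic and probabilistic tools. Sections \ref{s6} and \ref{s7} apply them to the iterates and to the flux. Section \ref{s8} proves Proposition \ref{key}.

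\section{Functional setup, iteration scheme and proof of the main theorems}\label{s2}
\subsection{Notation and parameters}
Fix
\[
\beta=0.36\ge2-2\alpha,\qquad\sigma=0.042,\qquad s_*=10^{-3},\qquad b=\tfrac12+\eps,
\]
where $\eps>0$ is chosen last. If $L$ is the largest frequency in an estimate, $A\la B$ means $A\le C_\eps L^{C\eps}B$ with $C$ independent of $\eps$. We omit errors that decay faster than any power of $L$. All bounds are uniform in $N$.

On a bounded time interval let
\[
\|a\|_{X_s}^2=\sum_nn^{-2s}\|a_n\|_{H^b}^2,\qquad\|F\|_{X'_s}^2=\sum_nn^{-2s}\|F_n\|_{H^{-1/2+2\eps}}^2,
\]
and write $X=X_0$, $X'=X'_0$. The operator $\cI F=-i\int_0^tF$ maps $X'_s$ to $X_s$, and $\cI\mathbf 1_{[0,T]}$ has norm $O(T^\eps)$. Let $\cA$ be the Banach algebra of sequences $(\vt_n(t))$ with norm $\sum_{j\ge1}\|\vt_j-\vt_{j-1}\|_{H^1(0,1)}$, where $\vt_0=0$.

\subsection{Eigenfunction estimates}
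Let $n_{(1)}\ge\dots\ge n_{(4)}$ be the ordered entries of $\vec n$.

\begin{lemma}\label{gam}
We have $\gamma=\gamma^0+\gamma^1$ and $|\gamma|\lesssim n_{(4)}$, with the following properties.
\begin{enumerate}
\item $\gamma^0$ is Lipschitz on $\R_+^4$. It vanishes if $n_{(1)}\ge n_{(2)}+n_{(3)}+n_{(4)}$, and equals $c_0n_{(4)}$ on the cone.
\item $|\gamma^1|\lesssim\sum_\pm\langle n_1\pm n_2\pm n_3\pm n_4\rangle^{-2}$, and $n\mapsto\gamma^1_{nnmm}$ has bounded variation uniformly in $m$.
\item The numbers $\gamma^\infty_{pp'}=\frac1{2\pi^3}\int_0^\pi r^{-2}\sin(pr)\sin(p'r)\,dr$ are $O(\min(p,p'))$, and $\gamma_{nnpp'}=\gamma^\infty_{pp'}+O(n^{-2})$ for $n\ge2\max(p,p')$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\gamma=\pi^{-3}\int_0^\pi r^{-2}\prod\sin(n_ir)\,dr$. Let $\gamma^0$ be the same integral over $(0,\infty)$. Expanding in cosines gives, with sums over $\iota\in\{\pm1\}^4$,
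\[
\gamma^0=-\sum\frac{\iota_1\iota_2\iota_3\iota_4}{32\pi^2}|\iota\cdot\vec n|,\qquad\gamma^1=-\sum\frac{\iota_1\iota_2\iota_3\iota_4}{16\pi^3}\int_\pi^\infty\frac{\cos(r\,\iota\cdot\vec n)}{r^2}\,dr .
\]
The first formula gives (1), because $n_{(1)}+n_{(4)}\le n_{(2)}+n_{(3)}$ on the cone. It also gives $|\gamma^0|\lesssim n_{(4)}$. Two integrations by parts in the second give (2). For (3), write $2\sin^2(nr)=1-\cos(2nr)$ and argue in the same way.
\end{proof}

\begin{lemma}\label{nu}
For $x\ge1$ we have $0\le\mu'\lesssim x^{\beta-1}$, $\mu''=-2c_0\rho$, and
\[
|\nu''(x)|+x^{-1}|\nu'(x)|\lesssim x^{-2\alpha-0.28},\qquad|\nu(x)|\lesssim x^{0.08}.
\]
Both $\mu$ and $\nu$ differ from their values at $N=\infty$ by $O(xN^{-1/2})$. The last assertion of Theorem \ref{quan} holds.
\end{lemma}
\begin{proof}
The claims on $\mu$ are immediate. A dyadic piece of the cone has sizes $L,L,M,K$, up to constants, with $L\ge M\ge K$. Its measure is $O(KM)$, with density $O(KM/y_i)$ in each variable $y_i$. On it,
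\begin{equation}\label{W}
(\min y_i)^2|\cC|\lesssim W:=K^2(KML)^{-2\alpha}.
\end{equation}
So $x|\nu''(x)|$ is bounded by the sum of $K^{1.36}M^{-0.64}L^{-2\alpha}$ over the pieces having a size comparable to $x$. This sum is $O(x^{0.72-2\alpha})$. Now integrate, using $\nu'(\infty)=\nu(1)=0$. The truncation affects only pieces with $L\gtrsim N$, which gives the comparison with $N=\infty$.

For $N=\infty$ we have $\cC=\rho_1\rho_2\rho_3\rho_4[y^{2\alpha}]$. Both $y^{2\alpha}$ and $\min(x,y)$ are concave in $y^2$, so their brackets have the same sign on the cone. By scaling, $x^{6\alpha-5}\nu(x)$ increases to a positive integral over the whole cone. It is finite for $\alpha<5/6$, since $\sum_{L\in2^\Z}L^{4-6\alpha}\min(1,L)<\infty$.
\end{proof}

\subsection{The gauged system}
By time reversal we only consider $t\ge0$. Call $\vec n$ \emph{trivial} if $(n_1,n_3)$ is a permutation of $(n_2,n_4)$. Set $\tilde\gamma=0$ on trivial quadruples, and otherwise
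\[
\tilde\gamma_{\vec n}=\gamma_{\vec n}-\mathbf 1_{n_1=n_4}\gamma^\infty_{n_2n_3}-\mathbf 1_{n_3=n_4}\gamma^\infty_{n_1n_2}.
\]
Let $\lambda_n=n^2+\mu(n)$ and $\Phi_n=t\lambda_n+t^2\nu(n)$. Write the modes of $u_N$ as
\begin{equation}\label{gauge}
u_n=n^{-\alpha}e^{-i(\Phi_n+\vt_n+\theta)}a_n,\qquad\theta=2\int_0^t\sum_{p\ne p'}\gamma^\infty_{pp'}u_p\bar u_{p'},
\end{equation}
where $\vt(0)=0$ and
\begin{equation}\label{eqt}
\dot\vt_n=2\sum_m\gamma_{nnmm}m^{-2\alpha}|a_m|^2-\mu(n)-2t\nu(n).
\end{equation}
With $z_n=g_n\mathbf 1_{n\le N}$, the equation becomes
\begin{equation}\label{eqa}
a=z+\cI\big(\cN_\vt(a)-\mathcal R(a)\big),\qquad\mathcal R(a)_n=\gamma_{nnnn}n^{-2\alpha}|a_n|^2a_n,
\end{equation}
where
\[
\cN_\vt(a)_{n_4}=\sum_{n_1,n_2,n_3}\frac{\tilde\gamma_{\vec n}\,n_4^\alpha}{(n_1n_2n_3)^\alpha}e^{-i[\Phi+\vt]}a_{n_1}\bar a_{n_2}a_{n_3}.
\]
Let $\chi_j(y)=\min(j,y)-\min(j-1,y)$, which equals $\mathbf 1_{y\ge j}$ on the integers. Define the flux
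\[
\cQ_j(a)(t)=-c_0\operatorname{Im}\int_0^t\sum_{\vec n}\frac{[\chi_j]\gamma_{\vec n}}{(n_1n_2n_3n_4)^\alpha}e^{-i[\Phi+\vt]}a_{n_1}\bar a_{n_2}a_{n_3}\bar a_{n_4}.
\]
These series are understood as limits of the sums over $n_{(1)}<2^k$. For any real $\vt$, symmetrization shows that a solution of \eqref{eqa} satisfies
\begin{equation}\label{flux}
2c_0\sum_{n\ge j}n^{-2\alpha}\big(|a_n(t)|^2-|z_n|^2\big)=\cQ_j(a)(t).
\end{equation}

\subsection{The main estimates}
Let $A=A(N,\vt)$ be the $k_0$-th iterate of $a\mapsto z+\cI\cN_\vt(a)$, starting from $z$.

\begin{proposition}\label{key}
There are $k_0$, $\eps$, $c>0$ and a random variable $Z\ge1$ with $\|Z\|_{L^p}\le Cp^C$ such that the following holds on $[0,1]$. For all $N$, all real $\vt$ with $\|\vt\|_\cA\le1$, and all $r$ with $\|r\|_{X_{s_*}}\le1$,
\begin{gather}
\|A-z\|_{X_{3/8}}+\sup_nn^{-0.01}\|A_n\|_{L^6}\le Z,\label{k1}\\
\|\cN_\vt(A+r)-i\dot A\|_{X'_{s_*}}\le Z,\label{k2}\\
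\sum_j\big\|\cQ_j(A+r)-2t(\nu(j)-\nu(j-1))\big\|_{L^4}\le Z.\label{k3}
\end{gather}
In these norms, each expression is $Z$-Lipschitz in $(\vt,r)$ and lies within $ZN^{-c}$ of its value at $N=\infty$. Moreover, $(\vt,a)\mapsto\cN_\vt(a)$ is Lipschitz from bounded subsets of $\cA\times X_{s_*}$ to $X'_{s_*}$.
\end{proposition}

\subsection{Proof of Theorems \ref{main} and \ref{quan} assuming Proposition \ref{key}}
We enlarge $Z$ to dominate the norms of the data used below. Since $|\mathcal R(a)_n|\lesssim n^{-0.64}|a_n|^3$, the bound \eqref{k1} controls $\mathcal R(A+r)$ in $\ell^2L^2_t$. So for $T=cZ^{-C}$ the map
\[
r\mapsto\cI\mathbf 1_{[0,T]}\big(\cN_\vt(A+r)-i\dot A-\mathcal R(A+r)\big)
\]
is a contraction of the unit ball of $X_{s_*}$. Its fixed point is Lipschitz in $\vt$, and $a=A+r$ solves \eqref{eqa} on $[0,T]$.

By Lemma \ref{gam} and \eqref{flux}, the increment of the right side of \eqref{eqt} from $n=j-1$ to $n=j$ is the expression in \eqref{k3}, plus
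\[
2c_0\Big(\sum_{n\ge j}\rho(n)|g_n|^2-\int\chi_j\rho\Big)+2\sum_m\big(\gamma^1_{j,j,m,m}-\gamma^1_{j-1,j-1,m,m}\big)m^{-2\alpha}|a_m|^2 .
\]
The first term is $O(j^{1/2-2\alpha})$ in $L^p(\PP)$, which is summable. In $\ell^1_j$ it differs from its value at $N=\infty$ by $O(N^{3/2-2\alpha})$. The second term has $\ell^1_jL^\infty_t$ norm $O(\|a\|_{X_\alpha}^2)$. Integration over $[0,\min(t,T)]$ gains $T^{1/4}$ in $\cA$. Hence \eqref{eqt} is also solved by contraction. The time $T$ does not depend on $N$ and has the stated tail. The fixed points $(\vt,r)$ converge as $N\to\infty$.

Let $N<\infty$. The last assertion of Proposition \ref{key} gives $a\in X_{s_*}$. It also gives uniqueness for \eqref{eqt}--\eqref{eqa} in $\cA\times X_{s_*}$, by the usual argument on short intervals. The pair obtained from $u_N$ through \eqref{gauge} lies in this class, so it is the pair we constructed.

Thus $a$ converges in $X_s$ for all $s>1/2$, and each $\Phi_n+\vt_n$ converges uniformly. So does $\theta$, by Lemma \ref{nonres}(d). Dominated convergence gives the convergence in $C_tH^s$, and \eqref{k1} gives the expansion with $\Theta_n=\vt_n+\theta$.

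Finally, the functions $e^{-i\Phi_n}$ are almost orthogonal in time. The part of $u_N(\cdot,x)$ at frequency $R$ is therefore $O(R^{0.51-\alpha}\min(R,|x|^{-1}))$ in $L^2_t$, and at most $R^{1/2}$ times this in $L^\infty_t$. Its $L^3_{t,x}$ norm is $O(R^{0.7-\alpha})$, uniformly in $N$. So $u_N\to u$ in $L^3$, and we can pass to the limit in \eqref{NLS}.\qed

\section{Counting estimates}\label{s3}
\begin{lemma}[Close pairs]\label{pairs}
Let $Q(x)=x_1^2-x_2^2+x_3^2$, let $m\in\Z$ be a nonsquare, and let $1\le\varrho\le L$. The number of pairs $x\ne x'$ in $\mathbb N^3$ with $Q(x)=Q(x')=m$, $|x|\lesssim L$ and $|x-x'|\le\varrho$ is $\la\varrho^2$.
\end{lemma}
\begin{proof}
Put $d=x'-x$ and $e=Q(d)$. The vectors $x,d$ are independent, and $Q(\xi x+\eta d)=m\xi^2-e\xi\eta+e\eta^2$. On a degenerate rational plane $Q$ takes only square values. So this binary form is nondegenerate, and $0<|e|\le\varrho^2$.

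By \cite[Proposition 3.4]{ELMV}, a nondegenerate integral binary form with coefficients $a_i$ has $O(f\max|a_i|^\eps)$ embeddings in $(\Z^3,Q)$ modulo $SO_Q(\Z)$. Here $f^2$ is the largest square dividing all the $a_i$.

Fix an orbit containing an admissible pair $(x,d)$. By discreteness, the number of its admissible pairs is bounded by a constant times the Haar measure of
\[
\{g\in SO_Q(\R):|gx|\lesssim L,\ |gd|\le2\varrho\}.
\]
The part of $\{Q=\pm1\}$ in a ball of radius $R$ about the origin has invariant measure $O(R)$, and here $R=2\varrho|e|^{-1/2}$. The stabilizer of $d$ is a one-dimensional torus. Since $gx$ and $gd$ determine $g$, we have $\|g\|\lesssim L^{C}$, so each fibre of $g\mapsto gd$ has measure $O(\log 2L)$. The total is therefore
\[
\la\sum_{f\le\varrho}f\sum_{0<|e|\le\varrho^2,\ f^2|e}\varrho|e|^{-1/2}\la\varrho^2.\qedhere
\]
\end{proof}

For four variables we use
\[
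v=(n_1-n_2,\ n_1+n_2,\ n_4-n_3,\ n_4+n_3),\qquad\Omega=v_1v_2-v_3v_4,\qquad d\Sigma=\frac{dv_2\,dv_3\,dv_4}{4v_2}.
\]
Let $B=L^\beta\le H\le L^{2/3}$. A \emph{cell} is a box of dimensions $L/B\times H^{-1}\times H^{-1}$ in the coordinates $(v_2,v_3/v_2,v_4/v_2)$, located where $v_2\sim L$ and $|v_3|,|v_4|\lesssim L$. Its measure is $V\sim L^2/(BH^2)$.

\begin{lemma}[Equidistribution]\label{cell}
Let $F$ be a smooth function of these three coordinates, supported in a cell, with bounded derivatives at the scale of the cell. For $0<|k|\lesssim B$,
\[
\sum_{\vec n\in\Z^4,\ \Omega=k}F=\mathfrak S(k)\int F\,d\Sigma+O(L^{1+\eps}B^{-1/2}),\qquad\mathfrak S(k)=\sum_\xi\mathfrak s_\xi e^{2\pi ik\xi}.
\]
Here $\xi$ runs over the rationals in $(-\frac12,\frac12]$ with denominator $q_\xi\lesssim L$. The coefficients do not depend on $F$ or on the cell, and satisfy $\mathfrak s_0=1$ and $|\mathfrak s_\xi|\lesssim q_\xi^{-2}$.
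\end{lemma}
\begin{proof}
By Fourier expansion, assume that $F$ is a product of functions of one coordinate. The condition $v_1\equiv v_2$, $v_3\equiv v_4\pmod2$ is a linear combination of conditions of the following form: $r_i\mid v_i$ for $i=1,3,4$, with $r_i\mid2$, and $\gcd(v_2,4)=r_2$. Write $v_i=r_iv_i'$ and divide the equation by $r_0=\gcd(r_1r_2,r_3r_4)$. We need $r_0\mid k$, and eliminating $v_1'$ leaves
\[
rv_3'v_4'\equiv-k'\pmod q,\qquad k'=k/r_0,\quad q=r_1v_2/r_0,\quad r=r_3r_4/r_0,\quad(r,q)=1 .
\]
Apply Poisson summation in $v_3',v_4'$. Since $q/v_2$ is constant, the result has the form
\[
H^{-2}\sum_{l,l'}\zeta_l\zeta'_{l'}\sum_q\phi(q)\sum_{f\mid(k',l',q)}f\,S\big(l,-\bar rk'l'/f^2;q/f\big),
\]
where $S$ is the Kloosterman sum. The sequences $\zeta,\zeta'$ are bounded, independent of $q$, and negligible beyond $L^\eps H$. The function $\phi$ is a bump of width $L/B$ at $q\sim L$.

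\emph{Zero frequencies.} For $l=l'=0$ the inner sum equals $q\sum_{q'\mid q}c_{q'}(k')/q'$, where $c_{q'}$ is the Ramanujan sum. For each $q'$ replace the sum over $q$ by an integral, at total cost $\la LH^{-2}$. This gives the main term and the bound on $\mathfrak s_\xi$. The mean over $k$ comes from $q'=1$. For each congruence condition it equals the density of that condition times $\int Fv_2^{-1}dv_2dv_3dv_4$. The densities add up to $1/4$, so $\mathfrak s_0=1$.

If $l\ne0=l'$, the inner sum is $\la(k'l,q)$, and these terms contribute $\la L/H$. The case $l=0\ne l'$ is symmetric.

\emph{Nonzero frequencies.} Fix $f$. We apply the Kuznetsov formula \cite[Theorem 1]{DI} to $\sum_c c^{-1}\phi_1(c)S(l,\bar rm;c)$, where $c=q/f$, $m=-k'l'/f^2$ and $\phi_1(c)=(fc/L)\phi(fc)$. The groups that occur are $\Gamma_0(q_0)$ with $q_0\mid8$, at the cusps $(\infty,\infty)$ or $(\infty,0)$. They have no exceptional spectrum \cite{Hu}.

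The Bessel functions have argument $4\pi\sqrt{|lm|}/c\la B^{1/2}H/L$, which is small. Their power series therefore separate $l$ from $m$. By Stirling's formula and integration by parts in $c$, the weight of the spectral parameter $t$ is
\[
\la B^{-1}\langle t\rangle^{-1/2}(1+|t|/B)^{-10}.
\]
For $|t|\le\eps$, first apply Cauchy's formula on the circle $|t|=2\eps$. Holomorphic forms have smaller weights.

The spectral large sieve \cite[Theorem 2]{DI} bounds the mean square over $|t|\le T$ of a linear form of length $U$ in the normalized Fourier coefficients by $O(T^2+U^{1+\eps})$ times the squared $\ell^2$ norm of its coefficients. This holds for all three parts of the spectrum. Our lengths are $\la H$ and $\la BH$, and both $\ell^2$ norms are $\la H^{1/2}$. By Cauchy--Schwarz the contribution is
\[
\la H^{-2}\cdot L\cdot B^{-1}\cdot H\max_{1\le T\le B}T^{-1/2}(T+\sqrt H)(T+\sqrt{BH})\lesssim LB^{-1/2}.\qedhere
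\]
\end{proof}

We use cells in the following situation. Suppose that $|\Omega|\lesssim B$, and that the largest, third largest and smallest frequencies have sizes $L\ge M\ge K\ge L^{2/3}$. By symmetry we may assume $n_1,n_2\sim L$, $n_3\sim M$ and $n_4\sim K$. Take $H=LK^{\beta-1}$. Then each $n_i$ varies by $O(n_i^{1-\beta})$ on a cell, so $\mu(n_i)$ and $\nu(n_i)$ vary by $O(1)$. The relevant cells have total measure $O(KM)$, and the relative error in Lemma \ref{cell} is
\begin{equation}\label{rel}
LB^{-1/2}/V\sim L^{1.18}K^{-1.28}.
\end{equation}

\section{Deterministic bounds}\label{s4}
\subsection{Blocks}
Split the nontrivial quadruples according to the dyadic sizes $n_i\in[L_i,2L_i)$. Let $L\ge M\ge K$ be the largest, third largest and smallest size, and put $Y=L/M$. We call the four positions \emph{legs}.

A quadruple is \emph{paired} if $\{n_1,n_3\}$ meets $\{n_2,n_4\}$. It then consists of two equal entries $m$ and two entries $p\ne p'$, of sizes $P\ge P'$, and $|\Omega|=|p^2-p'^2|$. We first distinguish three types:
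\begin{itemize}
\item[(D)] paired, with $n_4=m$;
\item[(P)] paired, with $n_4\in\{p,p'\}$;
\item[(T)] unpaired, with $n_{(1)}>n_{(2)}+4n_{(3)}$.
\end{itemize}
In $\cN_\vt$, the overlap of (D) and (P) is assigned to (D). The remaining quadruples have two \emph{high} legs of size $\sim L$, which differ by $O(M)$, and two \emph{low} legs of sizes $M,K$. They are of type (S) if $M\le L^{1/4}$ and the high legs have the same sign in $\Omega$. Otherwise they are \emph{generic}. The generic case with $M\ge L^{0.48}$ is called \emph{main}.

A \emph{block} is a kernel $h_{\vec n}(t)=d_{\vec n}(t)e^{-i[\Phi](t)}$ of one type and one set of sizes. The amplitude $d$ has compact support in time. It obeys, with all its time derivatives, the bounds that Lemma \ref{gam} gives for $\tilde\gamma n_4^\alpha(n_1n_2n_3)^{-\alpha}$. We also allow $\mu+2\tau\nu$ in place of $\mu$, for $|\tau|\le1$. For generic blocks and type (S),
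\begin{equation}\label{w}
|d|\lesssim w\,(L_4/L)^{3/2},\qquad w=(KM)^{\beta/2}M^{-1}\le M^{-0.64}.
\end{equation}
Such a block is \emph{normalized} by dividing it by $(L_4/L)^{3/2}$.

We identify $h$ with the form $\sum\int h_{\vec n}x_{1,n_1}\bar x_{2,n_2}x_{3,n_3}\bar x_{4,n_4}\,dt$ on $X^4$, whose norm is $\|h\|$. We write $h(x_1,x_2,x_3)$ for the associated trilinear map. A partition of the legs into two nonempty sets turns $h$ into an operator between Hilbert tensor products, called a \emph{flattening}.

\begin{remark}\label{free}
If $H^b$ is replaced by $L^2$ on one leg, the Hilbert--Schmidt norm of $h$ is still $O(L^C)$. By interpolation, the bounds below persist, in the sense of $\la$, with $H^{1/2-2\eps}$ on one free leg. The indicators $\mathbf 1_J$ of intervals and the functions
\[
f_\kappa(t)=\langle\kappa\rangle^{-1/2+2\eps}e^{i\kappa t}
\]
are uniformly bounded multipliers on that space. So we may insert them in $h$, and we may measure the output of a free leg in $X'$.
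\end{remark}

\subsection{Generic blocks}
In a generic block $|[\nu]|\lesssim M^\beta$, so $\hat h_{\vec n}$ lives within $E=L^\eps M^\beta$ of $-[\lambda]$. Call an interval of length $O(E)$ a \emph{window}. We use four facts.
\begin{enumerate}
\item[(F1)] If $[\lambda]$ lies in a given window, then so does $\Omega$, after a translation of the window. For high legs of opposite signs this holds because $|[\mu]|\lesssim M^\beta$. For equal signs, the window confines the high legs to an interval of length $O(M)$.
\item[(F2)] Two indices and $\Omega$ determine an unpaired quadruple up to $\la1$ choices, by the divisor bound.
\item[(F3)] Three indices and a window leave $\la(M/K)^\beta$ choices for the fourth, and $\la1$ unless it is the smallest leg. If $M<L^{0.48}$, the same holds for a high--low pair given the other pair. Note that $w^2(M/K)^\beta=M^{-1.28}$.
\item[(F4)] Suppose that $[\mu]$ and $[\nu]$ vary by $O(E')$ on a set $U$ of quadruples, with $E'\ge1$, and that $\Omega$ takes each value at most $r$ times on $U$. For a normalized block, Schur's test on the Gram matrix gives $\sum_U|\int h_{\vec n}f|^2\lesssim w^2E'r\|f\|_{L^2}^2$.
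\end{enumerate}

\begin{lemma}\label{flat}
The flattenings of a normalized generic block obey the following bounds, in the sense of $\la$:
\[
\begin{array}{ll}
\text{two legs against two:}&M^{-0.28};\\
\text{high--low against high--low, if }M<L^{0.48}:&M^{-0.64};\\
\text{a high leg against the rest:}&M^{-0.05},\text{ and }L^{-\sigma}\text{ for main blocks};\\
\text{a low leg against the rest:}&\min(1,L^{-0.05}Y^{0.3}).
\end{array}
\]
For normalized blocks, generic or of type \textup{(S)}, and every interval $J$,
\begin{equation}\label{HS}
\sum_{\vec n}\|\mathbf 1_Jh_{\vec n}\|_{H^{-b}}^2\la|J|L^{2\beta}.
\end{equation}
In particular $\|h\|_{\rm HS}\la L^\beta$.
\end{lemma}
\begin{proof}
Since $b>1/2$, it suffices to bound the flattenings of $\hat h_{\vec n}(\kappa)$ on $\ell^2$, uniformly in $\kappa$. Schur's test with (F1)--(F3) gives the first two lines.

For one leg against the rest, (F3) bounds the squared norm by $M^{-1.28}\mathsf D$, where $w^2\mathsf D$ is the supremum of $\sum|\hat h_{\vec n}(\kappa)|^2$ with that leg fixed. Cut each free low leg into intervals of length $L_i^{1-\beta}$, and each free high leg into intervals of length $\varrho=M^{1-\beta}$. Let $\mathsf n$ boxes meet the window. The interval of one high leg is essentially determined by the other intervals. So $\mathsf n\la M^{2\beta}$ if the fixed leg is high, and $\mathsf n\la M^{2\beta}Y$ if it is low.

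By (F4), $\mathsf D$ is bounded by the sum, over the boxes, of the largest multiplicity $r$ of a value $Q=m$ in the window. There are $O(\sqrt E)$ squares $m$, and each has $\la M$ representations in total, by (F2). For the other values use $r\le1+\sqrt{r(r-1)}$, Cauchy--Schwarz and Lemma \ref{pairs}. This gives
\begin{equation}\label{D}
\mathsf D\la M^{1.18}+\mathsf n+(\mathsf nE\varrho^2)^{1/2}.
\end{equation}

If the fixed leg is high, then $\mathsf D\la M^{1.18}$ and the norm is $\la M^{-0.05}$. This is at most $L^{-\sigma}$ when $M\ge L^{0.84}$. The other high leg takes $\la1+M^2/L$ values, so (F2) also bounds the norm by $M^{-0.46}+M^{0.54}L^{-1/2}$. This is $O(L^{-\sigma})$ for $L^{0.48}\le M\le L^{0.84}$.

If the fixed leg is low, fix the other low leg too and apply (F4) with $E'=1+ML^{\beta-1}$. This gives $\mathsf D\la M+M^{1.36}Y^{-0.64}$. Use this bound for $Y\ge M^\beta$ and \eqref{D} for $Y\le M^\beta$, to get $\mathsf D\la M^{1.18}Y^{1/2}$ in all cases. Hence the squared norm is
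\[
\la\min\big(M^{-0.1}Y^{1/2},\ M^{-0.28}+M^{0.08}Y^{-0.64}\big).
\]
The first entry equals $L^{-0.1}Y^{0.6}$ and is at most $1$ if $Y\le M^{0.2}$. Otherwise the second is $O(1)$.

We turn to \eqref{HS}. If $|\Omega|\gg|[\mu]|+|[\nu]|$, integration by parts gives
\begin{equation}\label{far}
\|\mathbf 1_Jh_{\vec n}\|_{H^{-b}}^2\lesssim|J|\,|\Omega|^{-1}\sup|d|^2,
\end{equation}
where $\sup|d|$ stands for the bound on $d$ and its derivatives. By (F2), the part $|\Omega|\gg B$ contributes $\la|J|w^2KM\le|J|M^{0.72}$. For $|\Omega|\lesssim B$ we use (F4) with $f=\mathbf 1_Je^{i\kappa t}$, and omit the factor $|J|$.
\begin{itemize}
\item If $M\le L^{5/6}$, fix the low legs. The high legs differ by $O(1+M^2/L)$, so we may take $E'=1+M^2L^{\beta-2}$. The total is $\la M^{0.72}E'\lesssim L^{0.63}$.
\item If $M\ge L^{5/6}$ and $K\le L^{2/3}$, take $E'=B$. The total is $\la K^{1.36}M^{-0.64}B$ when $M\sim L$. When $M\ll L$ the high legs have opposite signs and we may take $E'=M^\beta$. In both cases we get $K^{1.36}M^{-0.28}\le L^{0.68}$.
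\item Otherwise use cells and \eqref{rel}, and treat $\Omega=0$ by (F2). The total is $\la M^{0.72}+L^{1.18}M^{-0.56}\lesssim L^{0.72}$.\qedhere
\end{itemize}
\end{proof}

\subsection{Nonresonant blocks}
Let $D$ denote the derivative with respect to $(g_n)\in\ell^2$. Let $\|\cdot\|_\PP$ denote the $L^2(\PP)$ norm of the natural norm of a random vector or operator.

\begin{lemma}\label{nonres}
\textup{(a)} A normalized generic block with $M<L^{0.48}$ has $\|h\|\la M^{-0.14}L^{-1/2}$.

\textup{(b)} A nongeneric block has $G:=\|h\|(L_1L_2L_3)^{1/2}\la K^\beta(L_4/L)^{0.14}$.

\textup{(c)} For every block, with outputs measured in $X'$,
\[
\|\mathbf 1_Jh(z,z,z)\|_\PP\la|J|^{1/2}L_4^\beta(L_4/L)^{0.14},\qquad\|\E\,D(h(z,z,z))\|\la L^{-0.14}.
\]

\textup{(d)} The part $\max(p,p')\sim P$ of $\theta$ is $O(P^{-0.1}\|e^{-i\vt}a\|_{X_{0.51}}^2)$, uniformly in time.
\end{lemma}
\begin{proof}
We first prove (a), together with the bound
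\begin{equation}\label{pa}
\|h\|\la\sup|d|\,(P/P')^{\beta/2}P^{-1/2}\qquad\text{for paired blocks}.
\end{equation}
The latter is trivial if $P\la1$. For paired blocks we use windows of length $L^\eps P^\beta$.

Restrict to $|\Omega|\sim\Lambda$, where $\Lambda\gtrsim L$ in (a) and $\Lambda\gtrsim P$ in \eqref{pa}. One of the four functions, say $x$, has time frequency $\gtrsim\Lambda$. Write the other three as integrable superpositions of functions $e^{i\kappa t}\xi$ with $\xi\in\ell^2$. We must then bound
\[
\Lambda^{-1/2}\sup|d|\sum_{\vec n}y_{\vec n}|\xi\xi'\xi''|,
\]
where $y_{\vec n}$ is the $L^2$ norm of $\langle\kappa\rangle^b\hat x_n$ on a window centred at a fixed translate of $\pm[\lambda]$.

Group the legs into two high--low pairs in case (a), and into $(p,m),(p',m)$ in the paired case. Apply Cauchy--Schwarz with one pair in each factor. The factor containing $x$ costs the number of values of the other pair for which $[\lambda]$ lies in a given window. This is $\la(M/K)^\beta$, respectively $(P/P')^\beta$. The other factor costs the number of values of the first pair with $|\Omega|\sim\Lambda$. This is $O(M\Lambda/L)$, respectively $O(\Lambda/P)$. Taking square roots proves (a) and \eqref{pa}.

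Part (d) is \eqref{pa} with a single value of $m$, with $\mathbf 1_{[0,t]}$ on one of its legs, and with $|d|\lesssim P'(PP')^{-\alpha}\le P^{-0.64}(P'/P)^{\beta/2}$.

We prove (b) type by type. For (D), Lemma \ref{gam}(3) and \eqref{pa} give
\[
G\la P^{-0.64}(P'm)^{1/2}\min(1,P/m)^2\lesssim K^{1/2}L^{-0.14}.
\]
For (P) they give $G\la(PP')^{1/2}m^{-0.64}$ if $m\gtrsim P$, and $G\la P^{-0.8}$ if $m,P'\ll P$. Both are again $O(K^{1/2}L^{-0.14})$. In the remaining case $m\ll P\sim P'$ they give $G\la m^\beta$, and $L_4\sim L$.

For (T) and (S), one function has time frequency $\gtrsim L$, respectively $\gtrsim L^2$. Put it in $L^2_t$, sum the two smallest legs in $\ell^1$, and use Schur's test on the other two. For (T) we have $|\gamma|\lesssim(n_{(1)}-n_{(2)})^{-2}$, which gives
\begin{equation}\label{T}
G\la L^{-1/2}L_4^\alpha(L_1L_2L_3)^{1/2-\alpha}.
\end{equation}
This is $O((L_4/L)^\alpha)$ if some input has size $\sim L$. If none has, then $|\gamma|\lesssim L^{-2}$, and summing all legs in $\ell^1$ gives $G\lesssim L^{-0.14}$. For (S) we get $G\la(KM)^{1.18}L^{-1/2}L_4/L\le K^\beta L_4/L$.

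For (c), define the \emph{charge} of a monomial in $g,\bar g$ as the sequence of differences between its degrees in $g_n$ and $\bar g_n$. Monomials of different charges are orthogonal. So \eqref{HS} gives the first bound for generic blocks and type (S). For the other types use \eqref{far} and $\sum_{p\ne p'}|p^2-p'^2|^{-1}\la P'/P$. The squared norm is $\la|J|\sup|d|^2mP'/P$ for (D), and $\la|J|\sup|d|^2m^2P'/P$ for (P). For (T) it is $\lesssim|J|L^{-1}\sum|d|^2$, where $\sum_{n_4}\gamma^2\lesssim1$. In each case this is at most $|J|$ times the square of the bound just obtained for $G$. The crude bound used in Remark \ref{free} also carries the factor $|J|^{1/2}$.

The mean derivative vanishes for unpaired blocks. For paired blocks, the term where leg $i$ is differentiated has norm $\la GL_i^{-1/2}$. This is $\la L^{-0.14}$ whenever $G\la K^{1/2}L^{-0.14}$. In the remaining case of (P), the mean vanishes unless $L_i\sim L$, and then $m^\beta L^{-1/2}\le L^{-0.14}$.
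\end{proof}

\section{Probabilistic bounds}\label{s5}
We regard all spaces as real. We use three classical results, the first two for polynomials $F$ in Gaussian variables with values in a Banach space.
\begin{enumerate}
\item[(G1)] If $F$ has degree $k$, then $\|F\|_{L^p}\le(p-1)^{k/2}\|F\|_{L^2}$ for $p\ge2$, up to a constant depending on $k$.
\item[(G2)] $\|F-\E F\|_{L^p}\le\frac\pi2\|DF(g)g'\|_{L^p}$, where $g'$ is an independent copy of $g$ \cite[Theorem 2.2]{Pi}.
\item[(G3)] For $2\le p<\infty$, the norm of $\sum g_kA_k$ in $L^p(\PP;S_p)$ is at most $C_p$ times the larger of the Schatten $p$-norms of $(\sum A_kA_k^*)^{1/2}$ and $(\sum A_k^*A_k)^{1/2}$ \cite{LP}.
\end{enumerate}
Our operators have Hilbert--Schmidt norm $O(L^C)$. Taking $p$ large, we may therefore use (G3) for operator norms, in the sense of $\la$.

A \emph{leaf} is a dyadic piece of $z$. For a process $a(t;g)$ put
\[
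(S_\tau a)_n(t;g)=e^{-i\tau\lambda_n}a_n\big(t+\tau;(e^{i\tau\lambda_m}g_m)_m\big).
\]
Let $a$ be a centred polynomial in $g,\bar g$, supported at frequencies $n\sim R$. We call $a$ \emph{regular} if it is a leaf, or if, for some $\kappa$ and on every bounded time interval,
\begin{equation}\label{reg}
\|Da\|_\PP\lesssim1,\qquad\|a\|_\PP\lesssim R^\beta,\qquad\|S_\tau a-e^{i\kappa\tau}a\|_\PP\lesssim|\tau|^{1/2}R^{0.4}\quad(|\tau|\le1).
\end{equation}
Here $a$ is measured in $X$, and $Da$ as an operator from $\ell^2$ to $X$. Leaves satisfy the first and third bounds, and have norm $O(R^{1/2})$. If $a$ is regular, so is $S_\tau a$.

\begin{lemma}\label{fluct}
Let $a,a'$ be regular. A flattening of $h(a,\cdot,\cdot,\cdot)$ is $\la$ the larger of the two flattenings of $h$ obtained by adding the leg of $a$ to either side. The centred part of $h(a,a',\cdot,\cdot)$ is $\la$ the largest flattening of $h$ that separates the two free legs. Both bounds are in $\|\cdot\|_\PP$, and hold for any positions of $a,a'$.
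\end{lemma}
\begin{proof}
By (G2) we may replace $a$ by $Da\,g'$ in the first claim. Apply (G3) conditionally on $g$. The two operators that appear are the two flattenings of $h$, composed with $Da$ on one leg.

For the second claim, (G2) produces $h(Da\,g',a',\cdot,\cdot)$ and a symmetric term. By (G3), it is bounded by $\|Da\|$ times two flattenings of $h(\cdot,a',\cdot,\cdot)$. Conclude with the first claim, H\"older's inequality and (G1).
\end{proof}

\begin{proposition}[Random operator bound]\label{op}
Let $h$ be a normalized generic block, with two legs occupied by regular processes $a,a'$. Let $l$ be the number of low legs among the two free ones. The resulting bilinear form $\mathsf L$ satisfies
\[
\|\mathsf L\|_\PP\la L^{-\sigma}Y^{0.31l},\qquad\text{and}\qquad\|\mathsf L\|_\PP\la1\ \text{ if }l=1 .
\]
If the block is not main, $\sigma$ can be replaced by $2\sigma$.
\end{proposition}
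\begin{proof}
Let $F_{rr'}(t)=\E\,a^\pm_r(t)a'^\pm_{r'}(t)$, where the signs indicate conjugation as in $h$. We cut $F$ off smoothly outside the time support of $h$. The mean of $\mathsf L$ depends only on $F$. It vanishes if both processes are leaves, because the block is unpaired.

By (G2), the covariance operator of a centred $x'$ has norm $O(\|Dx'\|_\PP^2)$. Multiplication is bounded from the Hilbert tensor product $H^b\otimes H^b$ to $H^b$. Hence
\begin{equation}\label{cov}
\|\E\,x_rx'_{r'}\|_{\ell^2_{rr'}H^b}\lesssim\|x\|_\PP\|Dx'\|_\PP .
\end{equation}
So we may assume $\|F\|\lesssim L^\beta$. If a low leg is occupied, then $\|F\|\lesssim M^\beta$, unless that leg carries a leaf. In that case $\|F\|\lesssim M^{1/2}$, and every entry has $\|F_{rr'}\|_{H^b}\lesssim1$.

\emph{Case $M<L^{0.48}$.} If $l=0$, Lemma \ref{nonres}(a) gives $M^{0.86}L^{-1/2}\le L^{-2\sigma}$. If $l\ge1$, the centred part is $\la1$ by Lemmas \ref{flat} and \ref{fluct}. By the Schur bounds of Lemma \ref{flat}, the mean is $\la M^{-0.64}M^{1/2}$ for $l=1$, and $\la M^{-0.28}L^{0.36}$ for $l=2$. All these quantities are at most $L^{-2\sigma}Y^{0.31l}$.

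\emph{Case $M\ge L^{0.48}$.} Lemmas \ref{flat} and \ref{fluct} handle the centred part. For the mean, let $\lambda_{rr'}=\pm\lambda_r\pm\lambda_{r'}$, and let $R$ be the larger occupied frequency. The law of $g$ is invariant under rotations of the $g_m$. So \eqref{reg} and \eqref{cov} give, for some $\kappa_0$,
\[
\|e^{-i\tau(\lambda_{rr'}+\kappa_0)}F(\cdot+\tau)-F\|_{\ell^2H^b}\lesssim|\tau|^{1/2}R^{0.4}.
\]
Let $\Lambda=L^{8/15}$, and average in $\tau$ against a band-limited kernel at scale $1/\Lambda$. We obtain $F=F^\flat+O(\Lambda^{-1/2}R^{0.4})$, where $F^\flat_{rr'}$ is a smooth projection of $F_{rr'}$ to time frequencies $\lambda_{rr'}+\kappa_0+O(\Lambda)$.

The error contributes $\la M^{-0.28}\Lambda^{-1/2}R^{0.4}$. For $l=0$ this is at most $L^{-0.14}$. For $l\ge1$ it is at most
\begin{equation}\label{215}
M^{-0.28}L^{2/15}\le\min(1,L^{-0.14}Y^{0.28}).
\end{equation}

For $F^\flat$, fix the time frequencies of the free legs. This leaves a matrix $T_{nn'}$, where $n$ is the larger free leg. Its entries are negligible unless $\pm n^2\pm n'^2$ lies in a fixed interval of length $O(\Lambda)$. Thus
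\[
\|T\|^2\lesssim\sup_n(1+\Lambda/n)\sum_{n'}|T_{nn'}|^2 .
\]
Moreover, $|T_{nn'}|$ is bounded by $w\sum_{r,r'}\|\hat F^\flat_{rr'}\|_{L^2(I_{\vec n})}$, where $I_{\vec n}$ is a window centred at a fixed translate of $[\lambda]$. Apply Cauchy--Schwarz in $(r,r')$, and then (F3) to sum over $n'$.

Consider first the windows at distance at least $E$ from the origin. For them $\sum_{r,r'}\operatorname{dist}(I_{\vec n},0)^{-2b}\la1$, by (F1) and (F2). So they contribute $\la M^{-1.28}\|F\|^2$ to $\sum_{n'}|T_{nn'}|^2$. For each $(n,n')$ there remain $\la M^\beta$ pairs $(r,r')$. They contribute $\la M^{-0.92}\sum\|F_{rr'}\|_{H^b}^2$. For fixed $n$ this sum has $\la\Lambda^{1/2}M^\beta$ terms, since $n'$ takes $O(\Lambda^{1/2})$ values.

If $l\le1$ and $\|F\|\lesssim M^\beta$, we get $\|T\|\la M^{-0.1}\le L^{-0.048}$. If $l=1$ and the occupied low leg carries a leaf, we get $M^{-0.14}+M^{-0.28}\Lambda^{1/4}$, which is acceptable by \eqref{215}. If $l=2$, we get $(1+\Lambda/M)^{1/2}M^{-0.46}L^{0.36}\lesssim L^{-0.07}Y^{0.46}$.
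\end{proof}

Call $F$ a \emph{cubic node} if it is an odd polynomial of degree at most three, with values in $X$ at frequency $R$, such that
\[
\|F\|_\PP\lesssim R^\beta,\qquad\|DF\|_\PP\lesssim1,\qquad\|\E DF\|\lesssim R^{-0.14}.
\]

\begin{lemma}\label{star}
Let $h$ be a normalized main block. Let each $F_i$ be a leaf or a cubic node, with at least two cubic nodes. Then $|\E\,h(F_1,F_2,F_3,F_4)|\la L^{0.62}$.
\end{lemma}
\begin{proof}
Split each $F_i$ into Wick polynomials of degrees one and three. Their kernels have Hilbert--Schmidt norm $O(\|F_i\|_\PP)$, and all their flattenings are $O(1)$. For the latter, pair $DF_i-\E DF_i$ with vectors that are Wick polynomials of total degree two, and use (G1).

Wick's formula gives a sum over loopless multigraphs on $\{1,2,3,4\}$ with degrees one or three. Each term is a full contraction of $h$ with four kernels. For any ordering of these five tensors, composing operators bounds the term by the product of their norms, each taken between its earlier and its later legs. The first and last tensors are then in Hilbert--Schmidt norm.

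The graph either has a perfect matching or is a star. Suppose that $\{1,2\},\{3,4\}$ is a matching. An edge between two leaves gives zero, so we may assume that $F_1$ and $F_4$ are cubic nodes. The order $F_1,F_2,h,F_3,F_4$ gives $L^{0.72}M^{-0.28}\le L^{0.62}$.

Suppose that the graph is a star with centre $F_1$. Let $F_2$, at frequency $R$, be another cubic node. It enters only through $\E DF_2$. The order $h,F_2,F_3,F_4,F_1$ gives $L^{0.72}R^{-0.14}$, and the order $F_2,h,F_3,F_4,F_1$ gives $R^{0.36}L^{0.36}$. The smaller of the two is at most $L^{0.62}$.
\end{proof}

\section{Multilinear estimates I: the iterates}\label{s6}
Put $\sigma(s)=\min(\sigma,2s/15)$.

\begin{lemma}\label{step}
Let $h$ be any block. If two inputs are regular and input $i$ is free, then the resulting operator $\mathsf L:X\to X'$ satisfies
\begin{equation}\label{chain}
\|\mathsf L\|_\PP\,L_i^s\la L_4^{s-\sigma(s)}(L_4/L)^{0.14},\qquad0\le s\le0.4 .
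\end{equation}
For $s=\beta$ and a block that is not main, $\sigma(s)$ can be replaced by $2\sigma$. If at most one input is regular and the others range over the unit ball of $X_{s_*}$, the output is $\la L^{-s_*}$ in $X'_{s_*}$.
\end{lemma}
\begin{proof}
For a generic block, \eqref{w} and Proposition \ref{op} give
\[
\|\mathsf L\|_\PP\la(L_4/L)^{0.88}\min\big(1,L^{-\sigma}(L/L_i)^{0.31}\big).
\]
Since $2/15<\sigma/0.31$, this implies \eqref{chain}. For a nongeneric block the left side of \eqref{chain} is $\la GL_i^{s-1/2}\la K^{s-0.14}(L_4/L)^{0.14}$. The same two bounds give the improvement to $2\sigma$.

For the last assertion, use Lemma \ref{nonres}(b) if the block is nongeneric. For a main block, isolate a free high leg in Lemmas \ref{flat} and \ref{fluct}, which gives $L^{-\sigma+3s_*}$. For the other generic blocks use Lemma \ref{nonres}(a). It gives at most $L^{-0.3}$, unless the output and a regular input are both high. In that case it gives $M^{-0.14+2s_*}L^{-s_*}$.
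\end{proof}

Expand each factor of $e^{-i[\vt]}$ into its increments in $n$, and then into a Fourier series in time. This gives, on $[0,1]$,
\begin{equation}\label{atoms}
e^{-i[\vt](t)}=\sum_{\vec j\in\mathbb N^4,\ \kappa\in\Z}c_{\vec j,\kappa}(\vt)\,\langle\kappa\rangle^{-\eps}f_\kappa(t)\prod_i\mathbf 1_{n_i\ge j_i}.
\end{equation}
The map $\vt\mapsto c(\vt)\in\ell^1$ is bounded and Lipschitz on bounded subsets of $\cA$. We absorb the indicators into the amplitude $d$.

A \emph{tree} is a leaf, or a process $\cI(f_\kappa h(a_1,a_2,a_3))$, where the $a_i$ are trees and $h$ is a block of $\cN_0$ with such indicators. Here $d$ is constant in time, and cutoffs are inserted only to estimate on a given interval. Let $\varpi(a)=\prod_vL_v^{-\eps}$, where $L_v$ is the largest size at the vertex $v$. Put $s_1=\beta$ and $s_{k+1}=s_k-\sigma(s_k)$. Then $s_2=0.318$, $s_3=0.276$ and $s_k\to0$.

\begin{proposition}\label{trees}
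Let $a$ be a tree of depth $k\ge1$ at frequency $R$. Then $R^{-C_k\eps}\varpi(a)^{-1}a$ is regular. Moreover, in $X'$ and for intervals $J\ni0$,
\[
\|\dot a\|_\PP\lesssim\varpi(a)R^{s_k+C_k\eps},\qquad\|\mathbf 1_J\dot a\|_\PP\lesssim\varpi(a)|J|^{1/2}R^{\beta+C_k\eps}.
\]
\end{proposition}
\begin{proof}
We argue by induction, multiplying bounds by H\"older's inequality and (G1). At each step the factor $(L_4/L)^{0.1}$ turns a loss $L^{C\eps}$ into $R^{C'\eps}L^{-\eps}$. Trees are odd in $g$, hence centred.

For $k=1$ the two displayed bounds are Lemma \ref{nonres}(c). For $k>1$ put a deepest child $a_i$ in the free slot of \eqref{chain}. For the second bound, note that $a_i=\int_0^t\mathbf 1_J\dot a_i$ on $J$. The Leibniz rule and \eqref{chain} with $s=0$ bound $Da$.

It remains to check the third bound in \eqref{reg}. We have
\[
S_\tau a=(S_\tau a)(0)+e^{i\kappa\tau}\cI\big(f_\kappa h^\tau(S_\tau a_1,S_\tau a_2,S_\tau a_3)\big),\qquad h^\tau=e^{-i(2t\tau+\tau^2)[\nu]}h .
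\]
The norm of the first term has the same law as that of $a(\tau)$, so the bound on $\mathbf 1_J\dot a$ controls it. By Lemma \ref{nu}, $h^\tau-h$ is $(|\tau|L^{0.08})^{1/2}$ times a sum of at most two blocks. Replacing $h^\tau$ by $h$ therefore costs
\[
\la|\tau|^{1/2}L^{0.04}R^\beta(R/L)^{0.14}=|\tau|^{1/2}R^{0.4}(R/L)^{0.1}.
\]
Finally replace each $S_\tau a_i$ in turn by $e^{i\kappa_i\tau}a_i$, using \eqref{chain} with $s=0.4$. This proves \eqref{reg} with frequency $\kappa+\kappa_1-\kappa_2+\kappa_3$.
\end{proof}

\section{Multilinear estimates II: the flux}\label{s7}
\subsection{Reduction to one expectation}
By symmetry, let $n_4$ in $\cQ_j$ be the largest entry, or the larger of $p,p'$ for paired quadruples. Then $[\chi_j]=0$ unless $j\le n_4$, and the kernel is $n_4^{-2\alpha}$ times a block that is not of type (D). Insert \eqref{atoms}, and allow a factor $L_4$ for the sum over $j$. We are led to the forms
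\[
\fq=L_4^{-0.64}\,\mathbf 1_{[0,t]}f_\kappa h .
\]
For generic blocks $L_4\sim L$. For the others, Lemma \ref{nonres}(b) gives
\begin{equation}\label{qel}
\|\fq\|\la L^{-0.14}K^\beta(L_1L_2L_3L_4)^{-1/2}.
\end{equation}

\begin{lemma}\label{fluxlem}
Let each $x_i$ be a tree, or a dyadic piece of a function in the unit ball of $X_{s_*}$. In the second case put $\varpi(x_i)=1$ and take the supremum over that ball. Then, uniformly in $t$,
\[
\|\fq(x_1,x_2,x_3,x_4)\|_\PP\la L^{-0.004}\prod\varpi(x_i),
\]
provided that we subtract the expectation when three arguments are leaves and the fourth has depth one.
\end{lemma}
\begin{proof}
We omit the factors $\varpi$.

\emph{Step 1: at least two arguments are not leaves.} For nongeneric blocks, \eqref{qel} gives $L^{-0.14}K^{0.08}$. Let the block be generic. If three or more arguments are not trees, Lemmas \ref{flat} and \ref{fluct} give $L^{-0.6}$. Otherwise apply Proposition \ref{op}, with two non-leaf arguments on the free legs, including all those that are not trees. If one of them can be chosen to be of depth at least two, or not a tree, we get
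\[
L^{-0.64-\sigma+0.36+0.318}=L^{-0.004}.
\]
If the block is not main, we get $L^{-0.64-2\sigma+0.72}=L^{-0.004}$ in any case.

\emph{Step 2: exactly three arguments are leaves.} Suppose that the fourth, at frequency $R$, has norm $\la R^{0.276}$. Then \eqref{HS} or \eqref{qel} gives $L^{-0.004}$. By Lemma \ref{step} and Proposition \ref{trees}, this covers every fourth argument except trees of depth one, and trees of depth two whose root is a main block.

\emph{Step 3: fluctuations.} In the cases left, all arguments are trees. With one leg free, $\fq$ is a functional of norm $\la L^{-0.012}$. This follows from \eqref{qel} for nongeneric blocks, and from \eqref{HS} if the other arguments are leaves. Otherwise Proposition \ref{op} gives $L^{-0.64-\sigma+0.31+0.36}$. Since $\|Dx_i\|_\PP\la1$, (G2) bounds the centred part by $L^{-0.012}$.

\emph{Step 4: expectations.} Four leaves give zero, since the quadruples are nontrivial. Trees of depth one are cubic nodes, by Lemma \ref{nonres}(c) and Proposition \ref{trees}. So Lemma \ref{star} bounds the means left in Step 1 by $L^{-0.64+0.62}$.

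There remains $\fq(z,z,z,\cI f_{\kappa'}h'(F_1,F_2,F_3))$, in any order of the arguments. Here $h'$ is a main block with largest size $L'$ and output size $R$. Move $\cI$ onto the other factor by duality. The expression becomes $(\mathbf 1_{[0,1]}f_{\kappa'}h')(F_1,F_2,F_3,F_4)$, where $F_4$ is a primitive of the functional $\fq(z,z,z,\cdot)$.

We claim that $F_4$ is $R^{-0.64}(R/L)^{0.14}$ times a cubic node, up to $L^{C\eps}$. For generic $\fq$ this follows from Lemmas \ref{flat} and \ref{fluct}, and the mean derivative vanishes. Otherwise \eqref{qel} gives the first two bounds. The mean derivative is nonzero only for type (P), where it links $p$ to $p'$. Then $R\le L_4$, and Lemma \ref{nonres}(c) bounds it by $L_4^{-0.64}L^{-0.14}$. This proves the claim. Lemma \ref{star} and \eqref{w} now give
\[
(R/L')^{3/2}R^{-0.64}(R/L)^{0.14}L'^{\,0.62}\le\max(L,L')^{-0.02}.\qedhere
\]
\end{proof}

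\subsection{The collision integral}
Let $\mathcal K_j(t)$ be the sum of the expectations excluded in Lemma \ref{fluxlem}, for a fixed $\vt$ and without using \eqref{atoms}.

\begin{proposition}\label{kin}
For $\|\vt\|_\cA\le1$,
\[
\sum_j\sup_{0\le t\le1}\big|\mathcal K_j(t)-2t(\nu(j)-\nu(j-1))\big|\lesssim1 .
\]
The part involving a frequency larger than $L$ is $O(L^{-c})$. In this norm, $\mathcal K$ is Lipschitz in $\vt$.
\end{proposition}
\begin{proof}
\emph{Step 1: the formula.} The two vertices must carry opposite charges, hence opposite phases $\pm\Psi$, where $\Psi=[\Phi+\vt]$. All coefficients are real. So time enters only through
\[
\cP=2\operatorname{Re}\int_0^t\!\int_0^se^{-i\Psi(s)+i\Psi(s')}ds'ds=\int_0^te^{i\Psi}\int_0^te^{-i\Psi}.
\]
The last expression is holomorphic in $\vt$. We prove the bounds for complex $\vt$ with $\|\vt\|_\cA\le3$. The Lipschitz property then follows from Cauchy's estimate. Integration by parts gives $|\cP|\lesssim\Omega^{-2}$ whenever $|\Omega|\gg|[\mu]|+|[\nu]|$.

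The two vertices are either both paired or both unpaired. The paired terms have the form $\sum_{p\ne p'}c_{pp'}(\chi_j(p)-\chi_j(p'))\cP$. Each vertex contributes at most $\sum_m\min(m,P)\rho(m)\lesssim P^\beta$ to $c_{pp'}$, and the terms in which the vertices share $m$ are $O(1)$. Hence the paired terms are bounded by $\sum P^{2\beta-2}|p-p'|^{-1}$. All these series converge at a power rate.

For unpaired vertices, the depth-one tree has four possible positions, each with two Wick pairings. Their sum is
\[
c_0\sum_{\vec n\text{ unpaired}}\gamma^2\,\cC\,[\chi_j]\,\cP .
\]
On each dyadic box we compare this with the corresponding part of
\[
2t(\nu(j)-\nu(j-1))=2\pi t\,c_0\int(\gamma^0)^2\cC[\chi_j]\,d\Sigma .
\]

\emph{Step 2: easy regions.} Type (T) contributes $\lesssim L^{-1}\sum\gamma^2|\cC|\lesssim L^{-1}$. By \eqref{W} and (F2), the other terms with $|\Omega|\gg B$ contribute $\la WL\cdot KM/B\le L^{-0.28}$.

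If $|\Omega|\lesssim B$, label the variables as before \eqref{rel}. Then $\sum_j|[\chi_j]|\lesssim M$. The integral is $O(\mathcal S)$, where
\[
\mathcal S=WM\cdot KM\le K^{1.36}M^{0.36}L^{-1.64},
\]
and the sum is $\la\mathcal SB$. Both are $\la L^{-0.01}$ if $K\le L^{2/3}$. From now on $K\ge L^{2/3}$, and $L$ is large.

\emph{Step 3: cells.} No paired quadruple has $0<|\Omega|\lesssim B$. Take a smooth partition of unity by cells. On a cell, let $\psi$ be a smooth cutoff of $e^{i(s[\mu]+s^2[\nu])}$, frozen at one point. For $f$ of bounded variation supported in $[0,1]$,
\[
\Big|\int f\psi e^{iks}ds\Big|\lesssim\|f\|_{BV}\,\mathsf m(k),\qquad\mathsf m(k)=\sum_l\frac{|\hat\psi(-k-l)|}{\langle l\rangle},\qquad\sum_{|k|\lesssim B}\mathsf m(k)^2\la1 .
\]
Here $\|f\|_{BV}$ includes the supremum of $|f|$.

On the cell, freeze $\gamma^2\cC[\chi_j]$ and $\vt$, and replace $\mu,\nu$ by their affine approximations in each variable. The summand with $\Omega=k$ becomes $W\mathsf m(k)^2$ times a function to which Lemma \ref{cell} applies. It is nonzero for $O(M)$ values of $j$. By \eqref{rel}, the errors from that lemma total
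\[
\la\mathcal SL^{1.18}K^{-1.28}\le K^{0.08}M^{0.36}L^{-0.46}\le L^{-0.02}.
\]

We must also pay for these replacements, in the sum and in the integral. In the integral $\vt$ is extended to real indices as a step function. We measure the costs relative to $W\mathsf m(k)^2$.
\begin{itemize}
\item By Lemmas \ref{gam} and \ref{nu}, the replacements of $\mu$, $\nu$ and $\gamma^2\cC$ cost $O(K^{-\beta})$.
\item A hyperplane $\{y_i=\text{const}\}$ meets cells of total measure $O(KM\cdot K^{-\beta})$. So the boundary of the box, the jump of $\rho$ and the increments of $\vt$ also cost $O(K^{-\beta})$ on average.
\item On each cell, $[\chi_j]$ is nonconstant for $O(L^{1-\beta})$ values of $j$.
\end{itemize}
Lemma \ref{cell} bounds the number of points of a cell with $\Omega=k$ by $\la V+LB^{-1/2}$. The total cost is therefore $\la\mathcal S(K^{-\beta}+L^{1-\beta}/M)+L^{-0.02}\lesssim L^{-0.02}$.

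Up to these errors, the terms with $\Omega\ne0$ equal
\begin{equation}\label{mainterm}
c_0\sum_{k\ne0}\mathfrak S(k)\int(\gamma^0)^2\cC[\chi_j]\int_0^t\!\!\int_0^te^{ik(s-s')}e^{i(\varphi(s)-\varphi(s'))}ds\,ds'\,d\Sigma,
\end{equation}
where $\varphi=s[\mu]+s^2[\nu]+[\vt]$. We have added the terms $|k|\gg B$, at cost $\la\mathcal S/B$.

\emph{Step 4: the singular series.} As functions of $\omega=y^2$, for $y\gtrsim K$, Lemma \ref{nu} gives
\begin{equation}\label{conc}
-\partial_\omega^2\mu\ge cy^{-2-2\alpha}\mathbf 1_{y\le N},\qquad|\partial_\omega^2\nu|\lesssim K^{-0.28}y^{-2-2\alpha}.
\end{equation}
On the support of $\cC$, at least three variables are at most $N$. Fix $y_1,y_3$ and integrate in $y_4^2$, over an interval of length $O(K^2)$, with $y_2^2+y_4^2$ constant. By \eqref{conc}, the phase $(s-s')[\mu+(s+s')\nu]$ has second derivative of constant sign and of size $\gtrsim|s-s'|K^{-2-2\alpha}$. The amplitude, including the factor containing $\vt$, has total variation bounded by its natural size. It vanishes for all but $O(M)$ values of $j$.

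By van der Corput's lemma, the $d\Sigma$ integral in \eqref{mainterm}, summed over $j$, is therefore
\[
\lesssim|s-s'|^{-1/2}\mathcal SK^{\alpha-1},\qquad\text{where }\mathcal SK^{\alpha-1}\le L^{4-5\alpha}\le L^{-0.1}.
\]
In particular we may add $k=0$ to \eqref{mainterm}. Poisson summation in $k$ then produces $2\pi\sum_\xi\mathfrak s_\xi\delta(s-s'+2\pi\xi)$. The terms $\xi\ne0$ are $\la L^{-0.1}$, since $\sum_{\xi\ne0}q_\xi^{-2}|\xi|^{-1/2}\la1$. The term $\xi=0$ is exactly $2\pi t\,c_0\int(\gamma^0)^2\cC[\chi_j]\,d\Sigma$, whatever $\vt$ is.

\emph{Step 5: exact resonances.} Let $\Omega=0$, and put $\ell=n_{(3)}^2-n_{(4)}^2$ and $\ell'=n_{(2)}^2-n_{(4)}^2$. Then
\[
|[\mu]|=\int_0^\ell\!\int_0^{\ell'}|\partial_\omega^2\mu|(n_{(4)}^2+x+x')\,dx'dx,
\]
and there is a similar upper bound for $|[\nu]|$. We may assume $n_{(2)}\le N$. The region $x+x'\le\ell'$ carries at least half of the mass of any decreasing function of $x+x'$. So \eqref{conc} gives $|[\nu]|\ll|[\mu]|$ and
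\[
|[\mu]|\gtrsim K^{-2\alpha}\min(n_{(3)}-n_{(4)},K)^2 .
\]
Thus $|\cP|\lesssim\langle[\mu]\rangle^{-2}$. Summing over the two smallest entries with (F2), we bound these terms by $\la\mathcal SK^{\alpha-1}\le L^{-0.1}$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s8}
Choose $k_0\ge3$ with $s_{k_0}<s_*/2$, and then $\eps$ small in terms of $k_0$. By \eqref{atoms}, $A$ is a series of trees of depth at most $k_0$, and $\cI\cN_\vt(A)+z-A$ is a series of trees of depth $k_0+1$. Expand \eqref{k1}--\eqref{k3} accordingly. The terms are controlled as follows.
\begin{itemize}
\item For \eqref{k1}, use Proposition \ref{trees}. By (G2) it also gives $\|a_n(t)\|_{L^2(\PP)}\lesssim\varpi(a)n^{C\eps}$ for each tree $a$.
\item For \eqref{k2}, use Proposition \ref{trees} on the terms without $r$, and Lemma \ref{step} on the others.
\item For \eqref{k3}, use Lemma \ref{fluxlem}, and Proposition \ref{kin} for the excluded expectations.
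\end{itemize}
Norms in time are reached from bounds at a fixed time by (G1) and Minkowski's inequality. Each random term is then a multilinear map in $r$ whose norm is $O(p^C\prod_vL_v^{-\eps})$ in $L^p(\PP)$. The product runs over all its vertices, and the bound is uniform in the labels $(\vec j_v,\kappa_v)$.

At most $O(L_v^4)$ values of $\vec j_v$ matter at the vertex $v$, and each $\kappa_v$ carries the weight $\langle\kappa_v\rangle^{-\eps}$. Bound the supremum over the labels by an $\ell^p$ sum, with $p>10/\eps$. This keeps a factor $\prod L_v^{-\eps/2}$, which is summable over the blocks. The phase $\vt$ enters only through the coefficients $c(\vt)\in\ell^1$. For each $N$, this proves the bounds and the Lipschitz estimates simultaneously for all $(\vt,r)$, with a constant whose $L^p$ norm is $O(p^C)$. The case without random inputs in Lemma \ref{step} gives the last assertion of the proposition.

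It remains to compare $N$ with $\infty$. Let $\delta>0$ be small. The terms with some $L_v>N^\delta$ contribute $O(N^{-c})$, by the same estimates. In the other terms the leaves agree, and by Lemma \ref{nu} the phases $\Phi$ differ by $O(N^{\delta-1/2})$. Crude bounds show that these terms differ by $O(N^{C\delta-1/2})$. Thus the difference is $O(p^CN^{-c})$ in $L^p(\PP)$, with the supremum over $(\vt,r)$ inside the norm. The same holds for the Lipschitz constants. Summing $p$-th powers over $N$, with $p$ large and $c$ decreased, gives a single random variable $Z$ for all $N$.\qed

\end{document}
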